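\documentclass[a4paper,oneside,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\di}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Global strong solutions in $\RR^3$ for ionic Vlasov-Poisson systems without velocity moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

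\begin{document}
\maketitle

\begin{abstract}
Ions in a plasma with thermalised electrons obey a Vlasov equation coupled to a Poisson equation with an exponential nonlinearity. On $\RR^3$, two such systems are known to be globally well-posed for data with finite energy, a velocity moment of order greater than six, and pointwise decay in velocity. We remove the energy and moment hypotheses altogether. We only ask that the initial density have finite mass and a summable envelope in velocity, which is the weakest condition on the envelope that guarantees a strong solution. The solution is unique among all bounded weak solutions that do not gain mass, and its norms grow at most exponentially in time. The confining weight may be unbounded. The main new estimate bounds the Coulomb potential of a solution of a linear Vlasov equation, uniformly in space and time, by the space-time $L^2$ norm of the force.
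\end{abstract}

\section{Introduction}

This article concerns the Cauchy problem for a collisionless gas of ions moving through thermalised electrons. Electrons are much lighter than ions. On the time scale of the ions one may therefore suppose that they adjust instantly to the electrostatic potential $U$, with a density proportional to $ge^U$. The weight $g=e^{-H}$ accounts for an external confining potential $H$, and we normalise it by $\int_{\RR^3}g\di x=1$. In rescaled variables, the phase-space density $f(t,x,v)\ge0$ of the ions solves
\begin{equation}\label{eq:vlasov}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla U,\qquad f|_{t=0}=f_0,
\end{equation}
on $\RR^3\times\RR^3$. Write $\rho_f=\int f\di v$. The Vlasov-Poisson system with massless electrons is obtained by coupling \eqref{eq:vlasov} to one of the equations
\begin{align}
(VPME)_V:\qquad \Delta U&=ge^U-\rho_f,\label{eq:var}\\
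(VPME)_F:\qquad \Delta U&=\frac{ge^U}{\int_{\RR^3}ge^U\di x}-\rho_f.\label{eq:fixed}
\end{align}
The total charge of the electrons is variable in the first model and fixed in the second.

Global weak solutions on $\RR^3$ go back to Bouchut \cite{Bouchut}. The one-dimensional problem was studied by Han-Kwan and Iacobelli \cite{HKI}, the torus in dimensions two and three by Griffin-Pickering and Iacobelli \cite{GPI-torus}, and bounded domains by Cesbron and Iacobelli \cite{CI}. On $\RR^3$, Griffin-Pickering and Iacobelli \cite{GPI} proved that both models have a global solution with bounded spatial density, which is unique in that class. They assume that the initial energy is finite and that
\begin{equation}\label{hyp:old}
\int|v|^{m_0}f_0\di x\di v<\infty\ \ (m_0>6),\qquad f_0\le\frac{C}{(1+|v|)^r}\ \ (r>3),\qquad g\in L^1\cap L^\infty.
\end{equation}
To our knowledge this is still the best well-posedness theorem for these two systems.

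More is known for the classical Vlasov-Poisson system, which has no exponential term. After the work of Pfaffelmoser \cite{Pfaffelmoser} and of Lions and Perthame \cite{LP}, Pallard \cite{Pallard} propagated all moments of order $m>2$. He obtained solutions with bounded density from such a moment and a pointwise condition on the datum. Recently Wang \cite{Wang} used Serre's compensated integrability \cite{Serre} to show that bounded solutions of finite energy satisfy $\rho_f\in L^2_{t,x}$; see \cite{Katriadakis,Wu} for further developments. For infinite kinetic energy, Castella \cite{Castella} propagated space moments and low velocity moments, while Chen and Zhang \cite{CZ} and Grass \cite{Grass} constructed global classical solutions for certain classes of smooth data. Loeper \cite{Loeper} and Miot \cite{Miot} proved uniqueness under bounds on the spatial densities of both solutions being compared. Huang, Wu and Xiong \cite{HWX} proved uniqueness in the finite energy class when the initial moments $M_m$ satisfy $M_m^{1/m}\le Cm^{1/3}$ for all large $m$. They also showed that uniqueness can fail for a bounded datum with bounded spatial density and finite moments of every order.

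\subsection{Main Result}

We first fix the notion of solution. Let
\[
G(x)=\frac1{4\pi|x|},\qquad K(x)=-\nabla G(x)=\frac{x}{4\pi|x|^3}.
\]
Let $\rho\ge0$ with $\|\rho\|_{L^1}\le1$. We call $n\in L^1(\RR^3)$ an \emph{electron density for $\rho$} if
\begin{equation}\label{eq:PB}
n=ge^{U-\lambda},\qquad U=G*(\rho-n).
\end{equation}
Here $\lambda=0$ for \eqref{eq:var}, while for \eqref{eq:fixed} $\lambda$ is a real number such that $\int n\di x=1$. By Proposition~\ref{prop:stability} below there is at most one such $n$, and $\|n\|_{L^1}\le2$.

\begin{defn}\label{def:solution}
Let $f_0$ be a bounded probability density. A \emph{weak solution} on $[0,T]$ is a non-negative $f\in L^\infty((0,T)\times\RR^6)$, weakly-$*$ continuous in time, such that:
\begin{itemize}
\item $f(0)=f_0$ and $\int f(t)\di x\di v\le1$ for all $t$;
\item there is a measurable $n$ such that $n(t)$ is an electron density for $\rho_f(t)$ for almost every $t$;
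\item the Vlasov equation holds in the sense of distributions, with $E=K*(\rho_f-n)$.
\end{itemize}
It is a \emph{strong solution} if in addition $\rho_f\in L^\infty((0,T)\times\RR^3)$.
\end{defn}

The field of a weak solution lies in $L^\infty(0,T;L^1_{\rm loc})$, so the product $Ef$ makes sense. The solutions considered in \cite{GPI} have a bounded field, hence conserve mass, and are strong solutions in this sense.

Our hypothesis on the datum involves the unit cubes $Q_k=k+[-\frac12,\frac12)^3$, $k\in\ZZ^3$, in velocity space. Set
\begin{equation}\label{def:A}
a_k:=\|f_0\|_{L^\infty(\RR^3\times Q_k)},\qquad \cA[f_0]:=\sum_{k\in\ZZ^3}a_k .
\end{equation}

\begin{thm}[Global well-posedness]\label{thm:main}
Let $f_0$ be a probability density on $\RR^3\times\RR^3$ with $\cA[f_0]<\infty$. Let $g$ be a probability density on $\RR^3$ that belongs to $L^p$ for some $p>3$. Consider \eqref{eq:vlasov} coupled to either \eqref{eq:var} or \eqref{eq:fixed}.
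\begin{enumerate}
\item[(i)] There is a global strong solution $f$ with datum $f_0$. It conserves mass, and for all $t\ge0$
\begin{equation}\label{est:main}
\|G*\rho_f(t)\|_{L^\infty}\le C(1+t),\qquad \|E(t)\|_{L^\infty}+\|\rho_f(t)\|_{L^\infty}+\cA[f(t)]\le Ce^{Ct}.
\end{equation}
Moreover, for every $m>0$,
\begin{equation}\label{est:moments}
\int|v|^mf(t)\di x\di v\le\int\big(|v|+Ce^{Ct}\big)^mf_0\di x\di v .
\end{equation}
The constant $C$ depends only on $\cA[f_0]$, $p$ and $\|g\|_{L^p}$.
\item[(ii)] Suppose also that
\begin{equation}\label{hyp:g}
\sup_{1\le q<\infty}q^{-1}\|g\|_{L^q}<\infty,
\end{equation}
as is the case when $g$ is bounded. Then, for every $T>0$, $f$ is the only weak solution on $[0,T]$ with datum $f_0$.
\end{enumerate}
\end{thm}

\begin{remark}
The pointwise bound in \eqref{hyp:old} implies $\cA[f_0]<\infty$ by itself, so Theorem~\ref{thm:main} contains the main theorem of \cite{GPI}. The moment condition and the boundedness of $g$ are described there as essentially optimal, but neither is needed. Consider $f_0=c\,\one_{\{|x|<1\}}(1+|v|)^{-r}$. Condition \eqref{hyp:old} requires $r>9$, and finite energy requires $r>5$, whereas Theorem~\ref{thm:main} covers all $r>3$. It also covers
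\[
f_0=c\,\one_{\{|x|<1\}}(1+|v|)^{-3}\log^{-2}(2+|v|),
\]
which has no finite velocity moment of positive order. When a moment is finite, \eqref{est:moments} replaces the double exponential bound of \cite{GPI} by an exponential one, with no loss in the order. Condition \eqref{hyp:g} allows logarithmic singularities of $g$. We make no uniqueness claim when it fails.
\end{remark}

\begin{remark}
No weaker condition on the sequence $(a_k)$ guarantees a strong solution. Given any bounded sequence $a_k\ge0$ with $\sum a_k=\infty$, let $f_0=\sum_ka_k\one_{\{|x|<r_k\}}\one_{Q_k}(v)$. For suitable rapidly decreasing $r_k>0$, this is a bounded probability density with all moments finite. However $\rho_{f_0}(x)\to\infty$ as $x\to0$, while the datum of a strong solution has bounded spatial density by weak-$*$ continuity.
\end{remark}

\begin{remark}
With $n$ replaced by $0$, the proofs below give both parts of Theorem~\ref{thm:main} for the classical system $E=\pm K*\rho_f$. The sign plays no role.
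\end{remark}

\subsection{Strategy}

Section~\ref{sec:electric} contains the estimates for the nonlinear Poisson equation. Uniqueness is proved in Section~\ref{sec:uniqueness}. The a priori estimates and the construction of the solution are in Section~\ref{sec:density}.

\subsubsection{Control of the Electrostatic Potential}

Following \cite{HKI,GPI}, we separate the potential $\bar U=G*\rho_f$ of the ions from that of the electrons. The field of the electrons is bounded by $C\exp\|\bar U\|_{L^\infty}$. In \cite{GPI} the exponent is controlled by the energy. Without the energy, a bound for $\bar U$ by a power of the largest velocity increment would not prevent blow-up, because it would be exponentiated. We need a bound that does not involve that increment.

Such a bound holds for the linear Vlasov equation with an arbitrary force $F$. In Proposition~\ref{prop:linear} we show that
\[
\|\rho_f\|_{L^2_{t,x}}\le C\big(1+\|F\|_{L^2_{t,x}}\big),\qquad \|G*\rho_f\|_{L^\infty_{t,x}}\le C\big(1+\|F\|_{L^2_{t,x}}^2\big),
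\]
where $C$ depends only on $\cA[f_0]$. For the first inequality we apply the argument of Wang \cite{Wang} to the particles starting in each cube $Q_k$, in a frame moving with velocity $k$. This removes the need for moments. The second inequality is the main new estimate. We apply Serre's inequality to the part of the solution above each dyadic speed; a localised use of compensated integrability to improve velocity tails also appears in the work of Katriadakis \cite{Katriadakis}. The estimate is scale invariant, so bounding the dyadic shells one at a time would lose a logarithm. We avoid this loss by proving that the spatial densities of different shells are almost orthogonal in $L^2_{t,x}$.

\subsubsection{Existence and Uniqueness}

The $L^2$ norm of $E$, unlike its supremum, is bounded by $C\|\rho_f-g\|_{L^{6/5}}$ with no exponential loss. The two inequalities above therefore close, and a linear Gronwall inequality then controls the velocity increments. Energy conservation is never used.

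For uniqueness, we compare the trajectories of a weak solution with those of the strong one. Each pair is stopped when the velocities differ by one. Truncated distances of this kind are familiar from mean field limits \cite{LaPi}. The particles that have not been stopped have a bounded spatial density, and the mass of the others is controlled by the distance being estimated. Two $L^1$ stability estimates for the electron density treat these two populations. We conclude using the second order form of the characteristic equations, as in Miot \cite{Miot}.

\subsection{Proof of the Main Result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:existence} provides a global strong solution satisfying \eqref{est:main}. Its field is bounded on finite time intervals. By the last statement of Proposition~\ref{prop:lagrangian}, $f(t)$ is then the law at time $t$ of a random characteristic $(X_t,V_t)$ with initial law $f_0$. In particular mass is conserved. Since $|V_t-V_0|\le\int_0^t\|E(s)\|_{L^\infty}\di s\le Ce^{Ct}$, we obtain \eqref{est:moments}. Part (ii) follows from Theorem~\ref{thm:uniq}.
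\end{proof}

\subsection{Velocity Envelopes}

The hypothesis on $f_0$ turns a bound on velocity increments into a bound on the density. For $R\ge0$ let
\[
h_R(v):=\sum_{k\in\ZZ^3}a_k\one_{\{|v-k|\le1+R\}}.
\]

\begin{lem}[Control of the increments implies a density bound]\label{lem:envelope}
We have
\[
\int h_R\di v+\cA[h_R]\le C\cA[f_0](1+R)^3.
\]
If $f(t)$ is the image of $f_0$ under a measure-preserving flow that changes velocities by at most $R$, then $f(t,x,v)\le h_R(v)$ almost everywhere.
\end{lem}

\begin{proof}
A ball of radius $1+R$ meets at most $C(1+R)^3$ of the cubes, which gives the first claim. The image of $f_0\one_{Q_k}(v)$ is bounded by $a_k$ and vanishes for $|v-k|>1+R$. Summing over $k$ gives the second.
\end{proof}

\paragraph{Notation.} We write $\|\cdot\|_q$ for the norm of $L^q(\RR^3)$. The letter $C$ denotes a universal constant unless stated otherwise, and $C_g$ depends only on $p$ and $\|g\|_p$. We fix a standard non-negative mollifier $\theta_\varepsilon$ on $\RR^3$. For a random variable $Y$ and an event $S$ we write $\EE[Y;S]=\EE[Y\one_S]$. From now on, $f_0$ and $g$ satisfy the hypotheses of Theorem~\ref{thm:main}(i).

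\section{Electric Field Estimates}\label{sec:electric}

\subsection{Decomposition}

In this section all ion densities $\rho$ are non-negative and have mass at most one. If $n$ is an electron density for $\rho$, we write $U=\bar U+\widehat U$ and $E=\bar E+\widehat E$, where
\[
\bar U=G*\rho\ge0,\qquad \widehat U=-G*n\le0,\qquad \bar E=K*\rho,\qquad \widehat E=-K*n .
\]
A convolution with $K$ is given the value $0$ on the null set where it does not converge absolutely. The parameter $\lambda$ in \eqref{eq:PB} lets us treat the two models together.

\subsection{The Coulomb Kernel}

Let $h\ge0$. Splitting the convolutions at a radius $r$ and optimising in $r$ gives the standard bounds
\begin{equation}\label{est:kernel}
\|G*h\|_\infty\le C\|h\|_\infty^{1/3}\|h\|_1^{2/3},\qquad \||K|*h\|_\infty\le C\|h\|_\infty^{1/3}\|h\|_2^{2/3}.
\end{equation}
Splitting at $r=1$ gives
\begin{equation}\label{est:kernel-p}
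\|G*h\|_\infty+\||K|*h\|_\infty\le C_q(\|h\|_1+\|h\|_q),\qquad q>3 .
\end{equation}
In particular $\|G*g\|_\infty+\||K|*g\|_\infty\le C_g$. For $0<\delta\le e^{-2}$ and $r\ge0$ we define
\[
k_\delta(x)=\frac1{|x|^2(\delta+|x|)},\qquad
\omega(r)=\begin{cases}r(\log r)^2&\text{if }r\le e^{-2},\\ 4e^{-2}&\text{if }r>e^{-2}.\end{cases}
\]
The function $\omega$ is concave and non-decreasing, with $\omega(0)=0$. Note that $\int_{|x|\le1}k_\delta\di x\le C|\log\delta|$, and that $k_\delta\le1$ for $|x|\ge1$.

\begin{lem}\label{lem:kernel}
For all $x,y\ne0$,
\begin{equation}\label{est:K-diff}
|K(x)-K(y)|\le C(\delta+|x-y|)\big(k_\delta(x)+k_\delta(y)\big).
\end{equation}
If $h\ge0$ satisfies $\|h\|_q\le Nq$ for all $q\in[1,\infty)$, then for all $x,y\in\RR^3$
\begin{equation}\label{est:omega}
\int|K(x-z)-K(y-z)|\,h(z)\di z\le CN\omega(|x-y|).
\end{equation}
\end{lem}

\begin{proof}
If $|x|\le|y|$, then $|K(x)-K(y)|\le C\min\{|x|^{-2},|x-y||x|^{-3}\}$. We use the first bound when $|x|\le\delta$ and the second otherwise. This proves \eqref{est:K-diff}.

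For $|x-y|>e^{-2}$, \eqref{est:omega} follows from \eqref{est:kernel-p}. Otherwise take $\delta=|x-y|>0$ and $q=3|\log\delta|\ge6$. The conjugate exponent satisfies $q'\le6/5$ and $\delta^{3-3q'}=e^{q'}$. Hence
\[
\int_{|z|\le1}k_\delta^{q'}\di z\le C\delta^{3-3q'}(1+|\log\delta|)\le C|\log\delta|.
\]
H\"older's inequality gives $\|k_\delta*h\|_\infty\le\|h\|_1+C|\log\delta|\,\|h\|_q\le CN|\log\delta|^2$. We conclude by \eqref{est:K-diff}.
\end{proof}

\subsection{Existence and Regularity of the Electron Part}

We use a variational construction, as in \cite{GPI}. Jensen's inequality makes the functional coercive for both models, even when $g$ is unbounded.

\begin{prop}\label{prop:electron}
Every $\rho\in L^\infty$ has an electron density $n$ satisfying
\begin{equation}\label{est:electron}
e^{\widehat U-\lambda}\le C_g,\qquad n\le C_ge^{\|\bar U\|_\infty}g,\qquad \|\widehat E\|_\infty\le C_ge^{\|\bar U\|_\infty},
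\end{equation}
and
\begin{equation}\label{est:E-L2}
\|E\|_2\le C\|\rho-g\|_{6/5}\le C_g\big(1+\|\rho\|_2^{1/3}\big).
\end{equation}
\end{prop}

\begin{proof}
Let $\ell(s)=s$ in the variable charge case and $\ell(s)=\log s$ in the fixed charge case. On $\dot W^{1,2}=\{h\in L^6:\nabla h\in L^2\}$ consider
\[
J[h]=\frac12\|\nabla h\|_2^2+\ell\Big(\int ge^{\bar U+h}\di x\Big).
\]
Since $\bar U$ is bounded, $J[0]<\infty$. In both cases $\ell\ge\log$, so the inequalities of Jensen and Sobolev give
\[
J[h]\ge\frac12\|\nabla h\|_2^2+\int gh\di x\ge\frac12\|\nabla h\|_2^2-C\|g\|_{6/5}\|\nabla h\|_2 .
\]
A minimising sequence is therefore bounded, and a subsequence converges weakly and almost everywhere. By Fatou's lemma the limit $h$ is a minimiser. Variations in $C_c^\infty$ give
\[
\Delta h=n:=\ell'\Big(\int ge^{\bar U+h}\di x\Big)\,ge^{\bar U+h}\in L^1 .
\]
The function $h+G*n$ is harmonic and lies in $L^1+L^6$, so it vanishes by the mean value property. Thus $n$ is an electron density for $\rho$, with $\widehat U=h$.

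In the fixed charge case, Jensen's inequality also yields
\[
\lambda=\log\int ge^U\di x\ge\int g\widehat U\di x=-\int n\,(G*g)\di x\ge-C_g .
\]
Since $\widehat U\le0$, the first bound in \eqref{est:electron} holds for both models. The other two follow from it and \eqref{est:kernel-p}.

Finally, $\rho-n\in L^{6/5}$, so $U\in\dot W^{1,2}$ and $\|E\|_2^2=\int(\rho-n)U\di x$. Either $\lambda=0$ or $\int(n-g)\di x=0$. Hence
\[
\int(n-g)U\di x=\int g\,(e^{U-\lambda}-1)(U-\lambda)\di x\ge0 .
\]
It follows that $\|E\|_2^2\le\int(\rho-g)U\di x\le C\|\rho-g\|_{6/5}\|E\|_2$. Since $\|\rho\|_{6/5}\le\|\rho\|_1^{2/3}\|\rho\|_2^{1/3}$, this proves \eqref{est:E-L2}.
\end{proof}

\subsection{Stability Estimates}

A weak solution is only known to have $\rho\in L^1$. We therefore work in $L^1$, in the spirit of the contraction estimates of Brezis and Strauss \cite{BS}. We start from a form of Kato's inequality.

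\begin{lem}\label{lem:kato}
If $\mu\in L^1(\RR^3)$ and $c\ge0$, then $\int_{\{G*\mu>c\}}\mu\di x\ge0$.
\end{lem}

\begin{proof}
Put $w=G*\mu$. Let $\beta:\RR\to[0,1]$ be smooth and non-decreasing, and zero on $(-\infty,c+\delta]$ for some $\delta>0$. If $\mu\in C_c^\infty$, then $\beta(w)$ has compact support and $\int\mu\beta(w)=\int\beta'(w)|\nabla w|^2\ge0$. Convergence of $\mu$ in $L^1$ implies convergence of $w$ in $L^1_{\rm loc}$, and thus almost everywhere along a subsequence. So $\int\mu\beta(w)\ge0$ for all $\mu\in L^1$. Now let $\beta$ tend pointwise to $\one_{(c,\infty)}$.
\end{proof}

\begin{prop}[Stability of the electron density]\label{prop:stability}
Let $n_i$ be an electron density for $\rho_i$, $i=1,2$. Then $\|n_i\|_1\le2$ and
\begin{equation}\label{est:stab-L1}
\|n_1-n_2\|_1\le2\|\rho_1-\rho_2\|_1 .
\end{equation}
If moreover $\rho_1,\rho_2\in L^\infty$, then
\begin{equation}\label{est:stab-weak}
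\|n_1-n_2\|_1\le C_g\,e^{\max_i\|\bar U_i\|_\infty}\int g\,|\bar U_1-\bar U_2|\di x .
\end{equation}
\end{prop}

\begin{proof}
The mass bound needs proof only in the variable charge case. There, Lemma~\ref{lem:kato} gives $\int_{\{U_i>0\}}n_i\le\int\rho_i\le1$, and $n_i\le g$ on $\{U_i\le0\}$.

For the other claims it is enough to bound $\int(n_1-n_2)_+$ by half of the right hand side, assuming $c:=\lambda_1-\lambda_2\ge0$. Indeed, in the variable charge case $c=0$ and the indices can be exchanged. In the fixed charge case we label the indices so that $c\ge0$, and use $\int(n_1-n_2)=0$.

The function $n_1-n_2$ is non-negative on $S=\{U_1-U_2>c\}$ and non-positive elsewhere. Lemma~\ref{lem:kato} with $\mu=(\rho_1-\rho_2)-(n_1-n_2)$ gives
\[
\int(n_1-n_2)_+=\int_S(n_1-n_2)\le\int_S(\rho_1-\rho_2)\le\|\rho_1-\rho_2\|_1 .
\]
This proves \eqref{est:stab-L1}. In particular the electron density is unique, so \eqref{est:electron} applies to $n_i$ when $\rho_i$ is bounded.

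For \eqref{est:stab-weak}, let $n_*=ge^{\bar U_2+\widehat U_1-\lambda_1}$. Then $n_*-n_2$ is non-negative on $S'=\{\widehat U_1-\widehat U_2>c\}$ and non-positive elsewhere. Lemma~\ref{lem:kato} with $\mu=n_2-n_1$ gives $\int_{S'}(n_1-n_2)\le0$. Hence
\[
\int(n_1-n_2)_+\le\|n_1-n_*\|_1+\int_{S'}(n_*-n_2)\le2\|n_1-n_*\|_1 .
\]
By \eqref{est:electron}, $|n_1-n_*|\le C_g\,g\,|e^{\bar U_1}-e^{\bar U_2}|$, and \eqref{est:stab-weak} follows.
\end{proof}

For bounded $\rho$ we may now write $n[\rho]$ and $E[\rho]$ for the electron density and the total field.

\begin{lem}[Weak continuity of the field]\label{lem:continuity}
Suppose that $\rho_i\to\rho$ weakly-$*$ in $L^\infty$. Then $n[\rho_i]\to n[\rho]$ in $L^1$. Moreover $G*\rho_i\to G*\rho$ and $E[\rho_i]\to E[\rho]$ pointwise, with a uniform bound.
\end{lem}

\begin{proof}
The sequence is bounded in $L^1\cap L^\infty$, so it also converges weakly in $L^{4/3}$. Since $G,K\in L^1+L^4$, both $G*\rho_i$ and $K*\rho_i$ converge pointwise, with a uniform bound. By \eqref{est:stab-weak} and dominated convergence, $n[\rho_i]\to n[\rho]$ in $L^1$. These functions are bounded in $L^p$ by \eqref{est:electron}, so they also converge in $L^q$ for $3<q<p$. By \eqref{est:kernel-p} their fields converge uniformly.
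\end{proof}

\section{Uniqueness}\label{sec:uniqueness}

\begin{thm}[Weak-strong uniqueness]\label{thm:uniq}
Assume that $\cA[f_0]<\infty$ and that $g$ satisfies \eqref{hyp:g}. Let $f_1$ be a strong solution and $f_2$ a weak solution of the same model on $[0,T]$, both with datum $f_0$. Then $f_1=f_2$.
\end{thm}

We need to describe a weak solution by characteristics, which a priori may escape to infinity. For the classical system such a description is due to Ambrosio, Colombo and Figalli \cite{ACF}. The following version is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:lagrangian}
Let $f$ be a weak solution on $[0,T]$ with field $E$. On some probability space there are a random time $\zeta\in(0,T]\cup\{\infty\}$ and a random curve $Z_t=(X_t,V_t)$, defined for $t\in[0,T]$ with $t<\zeta$, with the following properties.
\begin{enumerate}
\item[(a)] $Z_0$ has law $f_0$. Almost surely, $Z$ is locally absolutely continuous and solves $\dot X=V$, $\dot V=E(t,X)$. If $\zeta\le T$, then $|Z_t|\to\infty$ as $t\uparrow\zeta$.
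\item[(b)] $\PP(t<\zeta,\ Z_t\in B)\le\int_Bf(t)\di x\di v$ for all $t\in[0,T]$ and all Borel sets $B\subset\RR^6$.
\item[(c)] $\PP(t<\zeta,\ Z_t\in B,\ V_0\in Q_k)\le a_k|B|$ for all such $t$ and $B$, and all $k\in\ZZ^3$.
\end{enumerate}
If $E$ is bounded, then $\zeta=\infty$ almost surely and $Z_t$ has law $f(t)$.
\end{prop}

We also use a second order form of Osgood's lemma; compare \cite{Miot}.

\begin{lem}\label{lem:osgood}
Let $\xi\ge0$ be continuous on $[0,T]$, with $\xi(t)\le C_0\int_0^t\int_0^s\omega(\xi(r))\di r\di s$. Then $\xi\equiv0$.
\end{lem}

\begin{proof}
Call the right hand side $Y$. Then $Y(0)=Y'(0)=0$, $Y'\ge0$ and $Y''\le C_0\omega(Y)$. Multiplying by $Y'$ and integrating gives $(Y')^2\le2C_0Y\omega(Y)$. Thus $Y'\le\sqrt{2C_0}\,Y|\log Y|$ as long as $Y\le e^{-2}$. Since $\int_0\frac{\di y}{y|\log y|}$ diverges, $Y\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
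In the rest of this section, constants may depend on $T$, $g$, $\cA[f_0]$ and $\|\rho_{f_1}\|_{L^\infty}$. We write $\rho_i$, $n_i$, $E_i$ for the quantities associated with $f_i$.

By \eqref{est:electron} we have $n_1\le Cg$. By \eqref{hyp:g} and Lemma~\ref{lem:kernel}, $E_1$ is bounded and
\begin{equation}\label{est:E1}
|E_1(t,x)-E_1(t,y)|\le C\omega(|x-y|).
\end{equation}
So the characteristic system of $E_1$ has a solution on $[0,T]$ from every initial point. It is unique by Lemma~\ref{lem:osgood}, and hence depends continuously on that point. Proposition~\ref{prop:lagrangian}, applied to $f_1$, shows that this flow carries $f_0$ to $f_1(t)$.

Let $Z^{(2)}$ and $\zeta$ be given by Proposition~\ref{prop:lagrangian} for $f_2$. Let $Z^{(1)}$ be the characteristic of $E_1$ starting from $Z^{(2)}_0$, so that $Z^{(1)}_t$ has law $f_1(t)$. Let $\tau$ be the first time at which $|V^{(1)}-V^{(2)}|=1$, with $\tau=\infty$ if there is none. If $\zeta\le T$ then $\tau<\zeta$, since otherwise $Z^{(2)}$ would stay bounded. We may therefore define
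\[
\eta(t):=\EE\big|V^{(1)}_{t\wedge\tau}-V^{(2)}_{t\wedge\tau}\big|\le1,\qquad \xi(t):=\int_0^t\eta(s)\di s .
\]
Write $d_t=|X^{(1)}_t-X^{(2)}_t|$. The definitions and Jensen's inequality give
\begin{equation}\label{est:stopped}
\PP(\tau\le t)\le\eta(t),\qquad \EE[d_t;t<\tau]\le\xi(t),\qquad \EE[\omega(d_t);t<\tau]\le\omega(\xi(t)).
\end{equation}

Let $\tilde\rho(t)$ be the spatial density of the particles that have not been stopped:
\[
\int\varphi\,\tilde\rho(t)\di x=\EE\big[\varphi(X^{(2)}_t);t<\tau\big].
\]
On $\{t<\tau\}$ we have $|V^{(2)}_t-V^{(2)}_0|\le R:=1+T\|E_1\|_{L^\infty}$. By property (c), the law of $Z^{(2)}_t$ restricted to this event has density at most $h_R(v)$. By property (b), $\tilde\rho\le\rho_2$. Since $\rho_2$ has mass at most one, Lemma~\ref{lem:envelope} and \eqref{est:stopped} yield
\begin{equation}\label{est:good}
\|\tilde\rho(t)\|_\infty\le C,\qquad \|\rho_2(t)-\tilde\rho(t)\|_1\le1-\PP(t<\tau)\le\eta(t).
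\end{equation}

We now write $E_1-E_2=K*(\rho_1-\tilde\rho)+K*(\tilde\rho-\rho_2)-K*(n_1-n_2)$. The characteristic equations give $\eta(t)\le\int_0^t\sum_{i=1}^4I_i(s)\di s$, where
\begin{align*}
I_1(t)&:=\EE\big[|E_1(t,X^{(1)}_t)-E_1(t,X^{(2)}_t)|;t<\tau\big],& I_2(t)&:=\int|K*(\rho_1-\tilde\rho)|\,\tilde\rho\di x,\\
I_3(t)&:=\int|K*(\tilde\rho-\rho_2)|\,\tilde\rho\di x,& I_4(t)&:=\int|K*(n_1-n_2)|\,\tilde\rho\di x .
\end{align*}
By Lemmas~\ref{lem:I12} and~\ref{lem:I34} below, $\eta(t)\le C\int_0^t(\omega(\xi)+\eta)\di s$. Gronwall's lemma gives $\eta(t)\le C\int_0^t\omega(\xi)\di s$. By Lemma~\ref{lem:osgood}, $\xi\equiv0$, and so $\eta\equiv0$.

Thus, almost surely, $\tau=\zeta=\infty$ and $Z^{(1)}=Z^{(2)}$. Property (b) now reads $f_1(t)\le f_2(t)$. As $f_1(t)$ has mass one and $f_2(t)$ has mass at most one, they are equal.
\end{proof}

\begin{lem}[Control of $I_1$ and $I_2$]\label{lem:I12}
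For almost every $t$, $I_1+I_2\le C(\omega(\xi)+\eta)$.
\end{lem}

\begin{proof}
The bound on $I_1$ follows from \eqref{est:E1} and \eqref{est:stopped}. For $\Gamma=K$ or $\Gamma=G$, and for almost every $x$,
\begin{equation}\label{eq:split}
\Gamma*(\rho_1-\tilde\rho)(x)=\EE\big[\Gamma(x-X^{(1)}_t)-\Gamma(x-X^{(2)}_t);t<\tau\big]+\EE\big[\Gamma(x-X^{(1)}_t);\tau\le t\big].
\end{equation}
Take $\Gamma=K$ and integrate the absolute value against $\tilde\rho$, which is bounded in $L^1\cap L^\infty$. By \eqref{est:omega} and \eqref{est:kernel-p},
\[
I_2\le C\,\EE[\omega(d_t);t<\tau]+C\,\PP(\tau\le t).
\]
We conclude by \eqref{est:stopped}.
\end{proof}

\begin{lem}[Control of $I_3$ and $I_4$]\label{lem:I34}
For almost every $t$, $I_3+I_4\le C(\omega(\xi)+\eta)$.
\end{lem}

\begin{proof}
For any $\mu\in L^1$ we have $\int|K*\mu|\,\tilde\rho\di x\le\||K|*\tilde\rho\|_\infty\|\mu\|_1\le C\|\mu\|_1$. By \eqref{est:good}, $I_3\le C\eta$. In the same way,
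\[
I_4\le C\|n_1-n[\tilde\rho]\|_1+C\|n[\tilde\rho]-n_2\|_1 .
\]
The second norm is at most $2\eta$, by \eqref{est:stab-L1} and \eqref{est:good}. The first involves two bounded ion densities, so \eqref{est:stab-weak} applies. Integrating $\nabla G$ along a segment gives
\[
\int g(x)\,|G(x-y)-G(x-y')|\di x\le\||K|*g\|_\infty|y-y'|.
\]
Together with \eqref{eq:split} for $\Gamma=G$ and \eqref{est:stopped}, this yields
\[
\|n_1-n[\tilde\rho]\|_1\le C\int g\,|G*(\rho_1-\tilde\rho)|\di x\le C(\xi+\eta).
\]
Finally $\xi\le T$, so $\xi\le C\omega(\xi)$ by the concavity of $\omega$.
\end{proof}

\section{Density Estimates}\label{sec:density}

The next proposition replaces both the conservation of energy and the propagation of moments in the existence proof.

\begin{prop}\label{prop:linear}
Let $F:(0,T)\times\RR^3\to\RR^3$ be bounded, measurable, and Lipschitz in $x$ uniformly in $t$. Assume that $\cF:=\|F\|_{L^2((0,T)\times\RR^3)}<\infty$. Let $f$ be the solution of
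\begin{equation}\label{eq:linear}
\partial_tf+v\cdot\nabla_xf+F\cdot\nabla_vf=0
\end{equation}
whose datum is a probability density $f_0$ with $A:=\cA[f_0]<\infty$. Then, with a universal constant $C$,
\begin{align}
\|\rho_f\|_{L^2((0,T)\times\RR^3)}&\le C\big(A^{1/3}+A^{2/3}\cF\big),\label{est:lin-L2}\\
\sup_{0\le t\le T}\|G*\rho_f(t)\|_\infty&\le C\big(A^{1/3}+A\cF^2\big).\label{est:lin-pot}
\end{align}
\end{prop}

We prove it in Subsections~\ref{sec:CI} and~\ref{sec:cube}, and apply it in Subsection~\ref{sec:construction}.

\subsection{Compensated Integrability}\label{sec:CI}

We use the following case of Serre's inequality \cite[Theorem 2.3]{Serre}. Let $\cT$ be a bounded, compactly supported field of positive semi-definite symmetric $4\times4$ matrices on $\RR_t\times\RR^3_x$. If its row-wise divergence $\Div\cT$ is a finite measure, with total variation $\|\Div\cT\|_{\mathcal M}$, then
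\[
\iint(\det\cT)^{1/3}\di x\di t\le C\|\Div\cT\|_{\mathcal M}^{4/3}.
\]
Suppose that the first component of $\Div\cT$ has total variation at most $\alpha$, and the other three at most $\beta$. For $\kappa>0$ let $D=\operatorname{diag}(\kappa,1,1,1)$. Applying the inequality to $D\cT(t/\kappa,x)D$ gives $\kappa^{5/3}\iint(\det\cT)^{1/3}\le C(\kappa^2\alpha+\kappa\beta)^{4/3}$. Optimising in $\kappa$, as in \cite{Serre}, we obtain
\begin{equation}\label{est:serre}
\iint(\det\cT)^{1/3}\di x\di t\le C\alpha^{1/3}\beta .
\end{equation}

For a bounded, compactly supported function $\phi\ge0$ of the velocity, set
\[
\cT[\phi]:=\int_{\RR^3}(1,v)\otimes(1,v)\,\phi(v)\di v .
\]
The case $\psi=0$ of the next lemma is Wang's determinant bound \cite{Wang}. The additional term is the source of the orthogonality between velocity shells.

\begin{lem}\label{lem:det}
Let $0\le\phi\le a$ be supported in $\{|v|\le W\}$, and let $\sigma=\int\phi\di v$. Let $\psi\ge0$ be bounded with compact support. Then, with a universal $c>0$,
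\[
\det\cT[\phi+\psi]\ge c\,a^{-2}\sigma^5\Big(\sigma+W^{-2}\int|v|^2\psi\di v\Big).
\]
\end{lem}

\begin{proof}
We may assume $\sigma>0$. Let $u$ and $\Sigma$ be the mean and the covariance matrix of the probability density $\phi/\sigma$. Then $\Sigma$ is positive definite and $\det\cT[\phi]=\sigma^4\det\Sigma$. By Markov's inequality, the ellipsoid $\{(v-u)\cdot\Sigma^{-1}(v-u)\le6\}$ carries at least half of the mass. Hence $\sigma\le Ca(\det\Sigma)^{1/2}$, that is, $\det\cT[\phi]\ge ca^{-2}\sigma^6$.

For a positive semi-definite matrix $M$ we have $\det(I+M)\ge1+\tr M$. Therefore
\[
\det\cT[\phi+\psi]\ge\det\cT[\phi]\,\Big(1+\int(1,v)\cdot\cT[\phi]^{-1}(1,v)\,\psi(v)\di v\Big).
\]
Let $v\ne0$ and $e=(0,v/|v|)$. Then $e\cdot\cT[\phi]e\le\sigma W^2$, and the Cauchy-Schwarz inequality gives
\[
|v|^2=\big((1,v)\cdot e\big)^2\le\sigma W^2\;(1,v)\cdot\cT[\phi]^{-1}(1,v).
\]
Inserting this in the previous inequality proves the lemma.
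\end{proof}

\subsection{Estimate for a Single Velocity Cube}\label{sec:cube}

\begin{lem}\label{lem:cube}
Let $F$ be as in Proposition~\ref{prop:linear}. Let $f$ solve \eqref{eq:linear} with a datum $0\le f(0)\le a$ of finite mass $m$, supported in $\{|v|\le1\}$. Then
\begin{align}
\|\rho_f\|_{L^2((0,T)\times\RR^3)}&\le C\big(a^{1/3}m^{2/3}+a^{2/3}m^{1/3}\cF\big),\label{est:cube-L2}\\
\sup_{0\le t\le T}\|G*\rho_f(t)\|_\infty&\le C\big(a^{1/3}m^{2/3}+a\cF^2\big).\label{est:cube-pot}
\end{align}
\end{lem}

\begin{proof}
We may assume that $m>0$ and, by monotone convergence, that $f(0)$ has compact support. Then $f$ has compact support in $[0,T]\times\RR^6$, and $0\le f\le a$. In this proof $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2((0,T)\times\RR^3)$.

\medskip\noindent\emph{Step 1: balance laws above a dyadic speed.}
Let $S_0=\{|v|<2\}$, and $S_j=\{2^j\le|v|<2^{j+1}\}$ for $j\ge1$. For $j\ge0$ define
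\[
\rho_j=\int_{S_j}f\di v,\qquad J_j=\langle|F|,\rho_j\rangle,\qquad P_j=\sum_{l\ge j-1}J_l,\qquad\text{where }J_{-1}:=m .
\]
Only finitely many of these quantities are non-zero.

Fix a smooth $\chi:\RR^3\to[0,1]$ that vanishes for $|v|\le1/2$ and equals $1$ for $|v|\ge1$. Put $\chi_0=1$, and $\chi_j(v)=\chi(2^{-j}v)$ for $j\ge1$. For $j\ge1$ we have $\chi_jf(0)=0$ and
\[
2^j|\nabla\chi_j|+|\nabla(v\chi_j)|+|\nabla(|v|\chi_j)|\le C\one_{\{|v|\ge2^{j-1}\}} .
\]
Integrating along characteristics, we find that for all $t\in[0,T]$
\begin{equation}\label{est:tail}
\int\chi_jf(t)\di x\di v\le C2^{-j}P_j,\qquad \int|v|\chi_jf(t)\di x\di v\le CP_j .
\end{equation}
These bounds also hold for $j=0$, since $P_0=m+\langle|F|,\rho_f\rangle$ and the initial speeds are at most one.

Let $\cT_j(t,x)=\cT[\chi_jf(t,x,\cdot)]$ for $0<t<T$, extended by zero to all $t\in\RR$. By \eqref{eq:linear},
\[
\Div\cT_j=\one_{(0,T)}\int f\,(F\cdot\nabla_v)\big[(1,v)\chi_j\big]\di v+\delta_{t=0}\int(1,v)\chi_jf(0)\di v-\delta_{t=T}\int(1,v)\chi_jf(T)\di v .
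\]
So \eqref{est:serre} applies with $\alpha=C2^{-j}P_j$ and $\beta=CP_j$, and gives
\begin{equation}\label{est:det-j}
\iint(\det\cT_j)^{1/3}\di x\di t\le C2^{-j/3}P_j^{4/3}.
\end{equation}
For $j=0$ we may instead take $\alpha=2m$. Lemma~\ref{lem:det} with $\phi=f$ and $\psi=0$ then yields
\[
\|\rho_f\|^2\le Ca^{2/3}m^{1/3}P_0\le Ca^{2/3}m^{1/3}\big(m+\cF\|\rho_f\|\big).
\]
This proves \eqref{est:cube-L2}.

\medskip\noindent\emph{Step 2: almost orthogonality of the shells.}
Let $l\ge j\ge0$. We apply Lemma~\ref{lem:det} with $\phi=f\one_{S_j}$ and $W=2^{j+1}$. We take $\psi=f\one_{S_l}$ if $l>j$, and $\psi=0$ if $l=j$. In both cases $\chi_jf\ge\phi+\psi$. The determinant is monotone on positive semi-definite matrices, so
\[
\det\cT_j\ge c\,a^{-2}\,4^{l-j}\rho_j^5\rho_l .
\]
Set $s_j:=a^{1/3}2^{-j/6}P_j^{2/3}$. By \eqref{est:det-j},
\[
\iint\rho_j^{5/3}\rho_l^{1/3}\di x\di t\le C2^{-2(l-j)/3}s_j^2,\qquad l\ge j .
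\]
In particular $\|\rho_l\|\le Cs_l$ for every $l$. By H\"older's inequality,
\begin{equation}\label{est:pair}
\langle\rho_j,\rho_l\rangle\le\Big(\iint\rho_j^{5/3}\rho_l^{1/3}\Big)^{3/5}\Big(\iint\rho_l^2\Big)^{2/5}\le C2^{-2(l-j)/5}s_j^{6/5}s_l^{4/5}.
\end{equation}
To balance the two exponents, we replace $(s_j)$ by a majorant that cannot decrease quickly:
\[
y_j:=\max_{0\le i\le j}2^{i-j}s_i>0 .
\]
Then $s_j\le y_j$, and $y_j\le2^{l-j}y_l$ for $l\ge j$. So \eqref{est:pair} shows that the functions $u_j=\rho_j/y_j$ satisfy
\[
0\le\langle u_j,u_l\rangle\le C2^{-|l-j|/5}\qquad\text{for all }j,l\ge0 .
\]
Let $e_j:=\langle|F|,u_j\rangle=J_j/y_j$. By Young's inequality for sequences, $\|\sum_je_ju_j\|^2\le C\sum_je_j^2$. On the other hand, $\sum_je_j^2=\langle|F|,\sum_je_ju_j\rangle\le\cF\,\|\sum_je_ju_j\|$. Hence
\begin{equation}\label{est:bessel}
\sum_{j\ge0}e_j^2\le C\cF^2 .
\end{equation}

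\medskip\noindent\emph{Step 3: summation over the shells.}
Consider the finite quantity
\[
\Lambda:=\sum_{j\ge0}2^{j/2}s_j=a^{1/3}\sum_{j\ge0}2^{j/3}P_j^{2/3}.
\]
We have $\|\rho_j(t)\|_\infty\le Ca2^{3j}$, and $\|\rho_j(t)\|_1\le C2^{-j}P_j$ by \eqref{est:tail}. Thus \eqref{est:kernel} gives
\begin{equation}\label{est:pot-Lambda}
\|G*\rho_f(t)\|_\infty\le C\sum_{j\ge0}(a2^{3j})^{1/3}(2^{-j}P_j)^{2/3}=C\Lambda .
\end{equation}
It remains to bound $\Lambda$. By the definition of $y_j$,
\[
\sum_{j\ge0}2^{j/2}y_j\le\sum_{i\ge0}2^{i/2}s_i\sum_{j\ge i}2^{-(j-i)/2}\le C\Lambda .
\]
We use in turn the bound $P_j^{2/3}\le\sum_{l\ge j-1}J_l^{2/3}$, the identity $J_l=e_ly_l$, H\"older's inequality and \eqref{est:bessel}:
\begin{align*}
\Lambda&\le a^{1/3}m^{2/3}+Ca^{1/3}\sum_{l\ge0}e_l^{2/3}\big(2^{l/2}y_l\big)^{2/3}\\
&\le a^{1/3}m^{2/3}+Ca^{1/3}\Big(\sum_{l\ge0}e_l^2\Big)^{1/3}\Big(\sum_{l\ge0}2^{l/2}y_l\Big)^{2/3}
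\le a^{1/3}m^{2/3}+C(a\cF^2)^{1/3}\Lambda^{2/3}.
\end{align*}
By Young's inequality, $\Lambda\le C(a^{1/3}m^{2/3}+a\cF^2)$. With \eqref{est:pot-Lambda}, this proves \eqref{est:cube-pot}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Write $f=\sum_kf_k$, where $f_k$ solves \eqref{eq:linear} with datum $f_0\one_{Q_k}(v)$. Let $m_k$ be its mass, so that $\sum_km_k=1$. The function $f_k(t,x+tk,v+k)$ solves \eqref{eq:linear} with the force $F(t,x+tk)$. Its datum is bounded by $a_k$ and supported in $\{|v|\le1\}$. This change of frame preserves $\cF$ and the left hand sides of \eqref{est:cube-L2} and \eqref{est:cube-pot}. Those estimates therefore hold for $f_k$, with $(a,m)=(a_k,m_k)$. We sum them over $k$, using H\"older's inequality in the form
\[
\sum_ka_k^{1/3}m_k^{2/3}\le A^{1/3},\qquad \sum_ka_k^{2/3}m_k^{1/3}\le A^{2/3}.\qedhere
\]
\end{proof}

\subsection{Construction of the Solution}\label{sec:construction}

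\begin{prop}\label{prop:existence}
Under the hypotheses of Theorem~\ref{thm:main}(i), each of the two models has a global strong solution satisfying \eqref{est:main}.
\end{prop}

\begin{proof}
In this proof $C$ depends only on $\cA[f_0]$, $p$ and $\|g\|_p$.

\medskip\noindent\emph{Step 1: approximation.}
For $\varepsilon\in(0,1)$, let $f^\varepsilon$ solve \eqref{eq:linear} with datum $f_0$ and the delayed, mollified force
\[
F^\varepsilon(t)=0\quad(t<\varepsilon),\qquad F^\varepsilon(t)=\theta_\varepsilon*E^\varepsilon(t-\varepsilon)\quad(t\ge\varepsilon).
\]
Here $\rho^\varepsilon=\rho_{f^\varepsilon}$ and $E^\varepsilon(t)=E[\rho^\varepsilon(t)]$. This defines $f^\varepsilon$ on successive intervals of length $\varepsilon$. Indeed, suppose that $f^\varepsilon$ has been constructed on $[0,i\varepsilon]$ with a bounded force. By Lemma~\ref{lem:envelope}, $\rho^\varepsilon$ is bounded and weakly-$*$ continuous there. By Proposition~\ref{prop:electron} and Lemma~\ref{lem:continuity}, $F^\varepsilon$ then satisfies the hypotheses of Proposition~\ref{prop:linear} on $[0,(i+1)\varepsilon]$.

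\medskip\noindent\emph{Step 2: the potential.}
Consider the finite quantities
\[
D(t)^2=\int_0^t\|\rho^\varepsilon\|_2^2\di s,\qquad \cF(t)^2=\int_0^t\|F^\varepsilon\|_2^2\di s,\qquad R(t)=\int_0^t\|F^\varepsilon\|_\infty\di s .
\]
By \eqref{est:E-L2} and H\"older's inequality,
\[
\cF(t)^2\le\int_0^t\|E^\varepsilon\|_2^2\di s\le C\int_0^t\big(1+\|\rho^\varepsilon\|_2^{2/3}\big)\di s\le C\big(t+t^{2/3}D(t)^{2/3}\big).
\]
By \eqref{est:lin-L2} and Young's inequality, $D(t)^2\le C(1+\cF(t)^2)\le C(1+t)+\frac12D(t)^2$. Hence
\begin{equation}\label{est:apriori}
D(t)^2+\cF(t)^2+\int_0^t\|\rho^\varepsilon\|_2^{2/3}\di s\le C(1+t).
\end{equation}
Estimate \eqref{est:lin-pot} now gives
\begin{equation}\label{est:apriori-pot}
\|G*\rho^\varepsilon(t)\|_\infty\le C(1+t).
\end{equation}

\medskip\noindent\emph{Step 3: the field.}
By Lemma~\ref{lem:envelope}, $\|\rho^\varepsilon(t)\|_\infty\le C(1+R(t))^3$. We bound the field of the ions by \eqref{est:kernel}, and that of the electrons by \eqref{est:electron} and \eqref{est:apriori-pot}:
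\[
\|E^\varepsilon(t)\|_\infty\le C\|\rho^\varepsilon(t)\|_2^{2/3}\big(1+R(t)\big)+Ce^{Ct}.
\]
Since $R(t)\le\int_0^t\|E^\varepsilon\|_\infty\di s$, Gronwall's lemma and \eqref{est:apriori} give $R(t)\le R_*(t):=Ce^{Ct}$. Therefore, uniformly in $\varepsilon$ and with a larger $C$,
\begin{equation}\label{est:apriori-field}
f^\varepsilon(t,x,v)\le h_{R_*(t)}(v),\qquad \|\rho^\varepsilon(t)\|_\infty+\|E^\varepsilon(t)\|_\infty+\|F^\varepsilon(t)\|_\infty\le Ce^{Ct}.
\end{equation}

\medskip\noindent\emph{Step 4: passage to the limit.}
For $\varphi\in C_c^\infty(\RR^6)$, the functions $t\mapsto\int\varphi f^\varepsilon(t)\di x\di v$ are uniformly Lipschitz on bounded intervals. By the Arzel\`a-Ascoli theorem, along a sequence $\varepsilon\to0$, $f^\varepsilon(t)$ converges weakly-$*$ in $L^\infty$, locally uniformly in $t$. The limit $f$ is non-negative and weakly-$*$ continuous. It satisfies $f(0)=f_0$, $\int f(t)\le1$ and $f(t)\le h_{R_*(t)}$.

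The majorant in \eqref{est:apriori-field} is integrable in $v$. Hence, for each $t>0$, both $\rho^\varepsilon(t)$ and $\rho^\varepsilon(t-\varepsilon)$ converge weakly-$*$ to $\rho_f(t)$. By Lemma~\ref{lem:continuity} and dominated convergence, $F^\varepsilon\to E[\rho_f]$ in $L^1_{\rm loc}([0,\infty)\times\RR^3)$. We can thus pass to the limit in the product $F^\varepsilon f^\varepsilon$, and $f$ solves \eqref{eq:vlasov}. The same lemma shows that $t\mapsto n[\rho_f(t)]$ is continuous in $L^1$, and that the bounds \eqref{est:apriori-pot} and \eqref{est:apriori-field} pass to the limit. The bound on $\cA[f(t)]$ follows from Lemma~\ref{lem:envelope}.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:lagrangian}}\label{app}

We first construct the curves by compactifying phase space, an idea taken from \cite{ACF}. We then compare them with smooth flows. For this we use the logarithmic functional of Crippa and De Lellis \cite{CDL}, with different weights for position and velocity as in \cite{BBC}. We set $E(t)=0$ on the null set of times at which it is undefined.

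\subsection{Construction of the Curves}

We use the superposition principle \cite[Theorem 3.4]{AC} in the following form. Let $(\mu_t)_{t\in[0,T]}$ be a narrowly continuous family of probability measures on $\RR^d$. Suppose that $\partial_t\mu+\dv(w\mu)=0$ for a Borel field $w$ with $\int_0^T\int|w|\di\mu_t\di t<\infty$. Then there is a probability measure on $C([0,T];\RR^d)$, concentrated on absolutely continuous integral curves of $w$, whose marginal at each time $t$ is $\mu_t$.

Write $z=(x,v)$ and $b(t,z)=(v,E(t,x))$. The function $|b|f$ is integrable on bounded subsets of $(0,T)\times\RR^6$. Hence there is a smooth $\kappa:\RR^6\to(0,\infty)$ such that $\Phi(z):=\kappa(z)(1,z)\in\RR^7$ satisfies
\begin{equation}\label{est:Phi}
\lim_{|z|\to\infty}\Phi(z)=0,\qquad \int_0^T\!\!\int\big(|\Phi|+|D\Phi|\big)|b|f\di z\di t<\infty .
\end{equation}
To obtain $\kappa$, sum a locally finite, compactly supported partition of unity with sufficiently small positive coefficients. The map $\Psi(y_0,y')=y'/y_0$ is smooth on $\{y_0>0\}$, and $\Psi\circ\Phi$ is the identity. The set $\Phi(\RR^6)\cup\{0\}$ is compact. Define
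\[
\mu_t=\Phi_\#\big(f(t)\di z\big)+\Big(1-\int f(t)\di z\Big)\delta_0,\qquad w(t,\Phi(z))=D\Phi(z)\,b(t,z),
\]
with $w=0$ outside $\Phi(\RR^6)$.

For $\varphi\in C^1(\RR^7)$ we have $\int\varphi\di\mu_t=\varphi(0)+\int(\varphi\circ\Phi-\varphi(0))f(t)\di z$. The function $\varphi\circ\Phi-\varphi(0)$ is bounded by a multiple of $|\Phi|$, so it vanishes at infinity. By \eqref{est:Phi} and a cutoff, it may be used as a test function in the Vlasov equation. Hence $\mu_t$ is narrowly continuous and solves the continuity equation with field $w$.

Let $\PP$ be given by the superposition principle. Almost every curve $\gamma$ stays in $\Phi(\RR^6)\cup\{0\}$, and $\gamma_0\ne0$ because $f_0$ has mass one. Let $\zeta$ be the first time at which $\gamma$ vanishes, with $\zeta=\infty$ if there is none. Then $Z_t=\Psi(\gamma_t)$, $t<\zeta$, satisfies (a) and (b).

If $E$ is bounded, no characteristic escapes to infinity, so $\zeta=\infty$. The left hand side of (b) is then a probability measure. Since $f(t)$ has mass at most one, equality holds in (b).

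\subsection{The Compression Bound}

It remains to prove (c). The field $E^\varepsilon:=\theta_\varepsilon*E=(\theta_\varepsilon*K)*(\rho_f-n)$ is bounded and Lipschitz in $x$, uniformly in time. Let $Z^\varepsilon=(X^\varepsilon,V^\varepsilon)$ be its characteristic starting from $Z_0$. The flow of $E^\varepsilon$ preserves Lebesgue measure. So the law of $Z^\varepsilon_t$ has density at most $\|f_0\|_{L^\infty}$, and
\begin{equation}\label{est:smooth-comp}
\EE\big[\varphi(Z^\varepsilon_t);V_0\in Q_k\big]\le a_k\int\varphi\di z\qquad\text{for }0\le\varphi\in C_c(\RR^6).
\end{equation}
We show that $Z^\varepsilon_t\to Z_t$ in probability on $\{t<\zeta\}$. Property (c) then follows from \eqref{est:smooth-comp}.

Fix $N\ge1$ and $0<\delta\le e^{-2}$, and set
\[
L=|\log\delta|^{1/2}\ge1,\qquad \Theta_s=|X^\varepsilon_s-X_s|+L^{-1}|V^\varepsilon_s-V_s| .
\]
Let $\sigma$ be the first time at which $|Z|\ge N$ or $|Z^\varepsilon-Z|\ge1$, with $\sigma=T$ if there is none. By (a), $\sigma<\zeta$. By \eqref{est:K-diff}, the function $M=Ck_\delta*(\rho_f+n)$ satisfies
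\[
|E(s,x)-E(s,y)|\le(\delta+|x-y|)\big(M(s,x)+M(s,y)\big),\qquad \int_{|x|\le N+1}M(s,x)\di x\le C_NL^2 .
\]
For almost every $s<\sigma$ it follows that
\[
\frac{\mathrm d}{\mathrm ds}\log\Big(1+\frac{\Theta_s}\delta\Big)\le L+\frac{M(s,X^\varepsilon_s)+M(s,X_s)}L+\frac{|E^\varepsilon-E|(s,X^\varepsilon_s)}\delta .
\]
On $\{s<\sigma\}$ both $Z_s$ and $Z^\varepsilon_s$ lie in the ball of radius $N+1$ in $\RR^6$. Their laws restricted to this event have bounded densities; for $Z_s$ this is property (b). Hence
\[
\EE\log\Big(1+\frac{\Theta_{t\wedge\sigma}}\delta\Big)\le C'\Big(L+\frac1\delta\int_0^T\!\!\int_{|x|\le N+1}|E^\varepsilon-E|\di x\di s\Big),
\]
where $C'$ depends only on $N$, $T$ and $\|f\|_{L^\infty}$. The last integral tends to zero as $\varepsilon\to0$.

Let $r\in(0,1)$ and consider the event
\[
\Omega_\varepsilon=\Big\{t<\zeta,\ \sup_{s\le t}|Z_s|<N,\ |Z^\varepsilon_t-Z_t|>r\Big\}.
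\]
On this event $|Z^\varepsilon-Z|\ge r$ at time $t\wedge\sigma$, so $\Theta_{t\wedge\sigma}\ge r/L$. By Markov's inequality,
\[
\limsup_{\varepsilon\to0}\PP(\Omega_\varepsilon)\le\frac{C'L}{\log\big(1+r/(L\delta)\big)} .
\]
The left hand side does not depend on $\delta$. The right hand side tends to zero as $\delta\to0$, because its denominator is asymptotic to $L^2$. Finally, $\PP(t<\zeta,\ \sup_{s\le t}|Z_s|\ge N)\to0$ as $N\to\infty$. This proves the convergence in probability, and with it Proposition~\ref{prop:lagrangian}. \qed

\begin{thebibliography}{99}

\bibitem{ACF}
L.~Ambrosio, M.~Colombo, and A.~Figalli.
On the Lagrangian structure of transport equations: the Vlasov-Poisson system.
\emph{Duke Math. J.}, 166(18):3505--3568, 2017.

\bibitem{AC}
L.~Ambrosio and G.~Crippa.
Continuity equations and ODE flows with non-smooth velocity.
\emph{Proc. Roy. Soc. Edinburgh Sect. A}, 144(6):1191--1244, 2014.

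\bibitem{BBC}
A.~Bohun, F.~Bouchut, and G.~Crippa.
Lagrangian flows for vector fields with anisotropic regularity.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 33(6):1409--1429, 2016.

\bibitem{Bouchut}
F.~Bouchut.
Global weak solution of the Vlasov-Poisson system for small electrons mass.
\emph{Comm. Partial Differential Equations}, 16(8-9):1337--1365, 1991.

\bibitem{BS}
H.~Brezis and W.~A. Strauss.
Semi-linear second-order elliptic equations in $L^1$.
\emph{J. Math. Soc. Japan}, 25:565--590, 1973.

\bibitem{Castella}
F.~Castella.
Propagation of space moments in the Vlasov-Poisson equation and further results.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 16(4):503--533, 1999.

\bibitem{CI}
L.~Cesbron and M.~Iacobelli.
Global well-posedness of Vlasov-Poisson-type systems in bounded domains.
\emph{Anal. PDE}, 16(10):2465--2494, 2023.

\bibitem{CZ}
Z.~Chen and X.~Zhang.
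Global existence to the Vlasov-Poisson system and propagation of moments without assumption of finite kinetic energy.
\emph{Comm. Math. Phys.}, 343(3):851--879, 2016.

\bibitem{CDL}
G.~Crippa and C.~De~Lellis.
Estimates and regularity results for the DiPerna-Lions flow.
\emph{J. Reine Angew. Math.}, 616:15--46, 2008.

\bibitem{Grass}
P.~Grass.
Microscopic derivation of Vlasov equations with singular potentials.
arXiv:2105.06509.

\bibitem{GPI}
M.~Griffin-Pickering and M.~Iacobelli.
Global strong solutions in $\RR^3$ for ionic Vlasov-Poisson systems.
\emph{Kinet. Relat. Models}, 14(4):571--597, 2021. arXiv:2006.14898.

\bibitem{GPI-torus}
M.~Griffin-Pickering and M.~Iacobelli.
Global well-posedness for the Vlasov-Poisson system with massless electrons in the 3-dimensional torus.
\emph{Comm. Partial Differential Equations}, 46(10):1892--1939, 2021.

\bibitem{HKI}
D.~Han-Kwan and M.~Iacobelli.
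The quasineutral limit of the Vlasov-Poisson equation in Wasserstein metric.
\emph{Commun. Math. Sci.}, 15(2):481--509, 2017.

\bibitem{HWX}
F.~Huang, J.~Wu, and H.~Xiong.
Sharp nonuniqueness for the three-dimensional Vlasov-Poisson system.
arXiv:2612.09784.

\bibitem{Katriadakis}
E.~Katriadakis.
Global well-posedness for the four-dimensional repulsive Vlasov-Poisson system and for Vlasov-Riesz equations.
arXiv:2609.09512.

\bibitem{LaPi}
D.~Lazarovici and P.~Pickl.
A mean field limit for the Vlasov-Poisson system.
\emph{Arch. Ration. Mech. Anal.}, 225(3):1201--1231, 2017.

\bibitem{LP}
P.-L. Lions and B.~Perthame.
Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system.
\emph{Invent. Math.}, 105(2):415--430, 1991.

\bibitem{Loeper}
G.~Loeper.
Uniqueness of the solution to the Vlasov-Poisson system with bounded density.
\emph{J. Math. Pures Appl. (9)}, 86(1):68--79, 2006.

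\bibitem{Miot}
E.~Miot.
A uniqueness criterion for unbounded solutions to the Vlasov-Poisson system.
\emph{Comm. Math. Phys.}, 346(2):469--482, 2016.

\bibitem{Pallard}
C.~Pallard.
Moment propagation for weak solutions to the Vlasov-Poisson system.
\emph{Comm. Partial Differential Equations}, 37(7):1273--1285, 2012.

\bibitem{Pfaffelmoser}
K.~Pfaffelmoser.
Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data.
\emph{J. Differential Equations}, 95(2):281--303, 1992.

\bibitem{Serre}
D.~Serre.
Divergence-free positive symmetric tensors and fluid dynamics.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35(5):1209--1234, 2018. arXiv:1705.00331.

\bibitem{Wang}
Z.~Wang.
A critical density estimate for the Vlasov-Poisson system: energy conservation and moment propagation.
arXiv:2607.26840.

\bibitem{Wu}
J.~Wu.
Moment propagation for the Vlasov-Poisson system with gyroscopic forces, velocity diffusion, and specular reflection.
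arXiv:2610.21745.

\end{thebibliography}
\end{document}
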